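\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Pf}{\mathfrak{P}}
\newcommand{\Kf}{\mathfrak{K}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Ub}{\mathbb{U}}
\newcommand{\HB}{\mathbb{H}_{\mathrm{B}}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\kF}{k_{\mathrm{F}}}
\newcommand{\BF}{B_{\mathrm{F}}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\op}{\mathrm{op}}
\newcommand{\hc}{\mathrm{h.c.}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

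\title{Optimal Norm Approximation for\\ Fermionic Many--Body Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ fermions on the three--dimensional torus in the mean--field regime with $\hbar\simeq N^{-1/3}$. We approximate the wave function in norm by a quasifree evolution of exactly bosonic particle--hole pairs. For excitations of the Fermi ball we treat all square integrable potentials of positive type. The error is $O(\hbar|t|)$ for $V\in H^{1/2}$ and $O(\hbar|\log\hbar|^{1/2}|t|)$ for the Coulomb potential. The previous bound was $O(\hbar^{1/15}|t|)$, for potentials with finitely many Fourier modes. For regular potentials we also obtain the rate $\hbar$ around every time--dependent Hartree solution with semiclassical initial data. We complement these estimates with matching lower bounds.
\end{abstract}

\tableofcontents

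\section{Introduction}

The random phase approximation (RPA) of Bohm and Pines \cite{BP53}, in the form given to it by Sawada \cite{Saw57}, treats the particle--hole pairs of a dense Fermi gas as bosons with a quadratic Hamiltonian. For the ground state energy in the mean--field regime this picture has been justified in \cite{BNPSS20,BNPSS21,BPSS23,CHN23a}, and for the Coulomb potential in \cite{CHN23b,CHN24}. Less is known about the time evolution. Hartree--Fock theory describes the reduced density matrices \cite{EESY04,BPS14}, but not the wave function. The only norm approximation known to us (see also the discussion in \cite{BBM26}) is that of Benedikter, Nam, Porta, Schlein, and Seiringer \cite{BNPSS22}. It concerns pair excitations built from patches on the surface of the stationary Fermi ball. It requires $\hat V$ to be non--negative with finite support, and its error is $C_m\hbar^{1/15}|t|$ for $m$ excitations.

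Here we obtain the optimal rate $\hbar$, without patches. We extend the approximation to singular potentials, including the Coulomb potential. For regular potentials of either sign, we extend it to initial data that are neither translation invariant nor stationary. The main tool is an exact formula for the action of the Hamiltonian on Slater determinants, which we regard as images of bosonic coherent states.

\subsection{Fermi Gas in the Mean--Field Scaling Regime}

Let $\mathbb{T}^3=\mathbb{R}^3/2\pi\mathbb{Z}^3$. We write $|p\rangle$, $p\in\mathbb{Z}^3$, for the normalized plane waves and $e_k$ for multiplication by $e^{ik\cdot x}$. On $\bigwedge^NL^2(\mathbb{T}^3)$ we consider
\[
H_N=-\hbar^2\sum_{j=1}^N\Delta_{x_j}+\frac1N\sum_{i<j}V(x_i-x_j)\;,\qquad V(x)=\sum_{k\ne0}\hat V(k)e^{ik\cdot x}\;,
\]
with $\hat V\in\ell^2$ real and even. (A zero mode would only shift the energy.) The small parameter is
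\[
\eps:=(N\hbar)^{-1/2}\;,
\]
which is of order $\hbar$ when $\hbar\simeq N^{-1/3}$. With $\dG(Z)=\sum_jZ_j$ and $\Gamma(Z)=Z^{\otimes N}$,
\begin{equation}\label{eq:H}
\hbar^{-1}H_N=\dG(-\hbar\Delta)+\frac{\eps^2}2\sum_k\hat V(k)\big(\dG(e_k)\dG(e_{-k})-N\big)\;.
\end{equation}

\paragraph{Hartree dynamics.} Let $\omega$ be an orthogonal projection of rank $N$ with range in $H^2(\mathbb{T}^3)$, let $q:=1-\omega$, and let $\Psi_\omega$ be the corresponding Slater determinant. The Hartree evolution is $\omega_t=u_t\omega u_t^*$, where $u_0=1$ and
\begin{equation}\label{eq:hartree}
i\hbar\partial_tu_t=\mathsf h_tu_t\;,\qquad \mathsf h_t=-\hbar^2\Delta+\frac1N\sum_k\hat V(k)\tr(\omega_te_{-k})\,e_k\;.
\end{equation}

\paragraph{Homogeneous gas.} By this we mean the case in which $\omega$ projects onto the plane waves in the Fermi ball $\BF=\{p\in\mathbb{Z}^3:|p|\le\kF\}$, with $N=|\BF|$ and $\hbar=(3/4\pi)^{1/3}\kF^{-1}$. Then $\omega_t=\omega$, and we set $E_N^{\rm pw}:=\langle\Psi_\omega,H_N\Psi_\omega\rangle$.

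\subsection{Bosonization Map}

A particle--hole pair is an element of the Hilbert space
\[
\Pf:=\{f\text{ Hilbert--Schmidt on }L^2(\mathbb{T}^3):\ f=qf\omega\}\;.
\]
For operators and tensors, $\|\cdot\|$ is the Hilbert--Schmidt norm, and $\|\cdot\|_\op$ is the operator norm. Since $fg=0$ for $f,g\in\Pf$, the pair creation operators $b^*(f):=\dG(f)$ commute. The number of pairs is $\Nc:=\dG(q)$, and $P_n$ is the projection onto $\{\Nc=n\}$.

Let $\mathcal F_\B$ be the \emph{bosonic} Fock space over $\Pf$, with vacuum $\Omega$, creation operators $c^*(f)$, number operator $\Nc_\B$, and Weyl operators $W(f)=e^{c^*(f)-c(f)}$. We extend $b^*$ and $c^*$ linearly to $\Pf^{\otimes n}$, so that $b^*(f\otimes g)=b^*(f)b^*(g)$. The \emph{bosonization map} $J:\mathcal F_\B\to\bigwedge^NL^2(\mathbb{T}^3)$ is defined by
\[
J\,c^*(f_1)\cdots c^*(f_n)\Omega:=b^*(f_1)\cdots b^*(f_n)\Psi_\omega\;.
\]
On the $n$--boson sector it antisymmetrizes in the particles and in the holes. There it has norm at most $\sqrt{n!}$, and it vanishes if $n>N$. It is almost isometric on products of pairs with $\|f\|_\op\ll\|f\|$ (Lemma~\ref{lem:mbos}).

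\paragraph{Effective Hamiltonian.} Let $\phi_k:=qe_k\omega\in\Pf$. The density fluctuation and its bosonic counterpart are
\[
\rho_k:=\dG(e_k)-\tr\omega e_k\;,\qquad \rho_k^\B:=c^*(\phi_k)+c(\phi_{-k})\;.
\]
We compare the operators
\begin{equation}\label{eq:W}
\Wc:=\frac{\eps^2}2\sum_k\hat V(k)\big(\rho_k\rho_{-k}-\|\phi_k\|^2\big)\;,\qquad
\Wc_\B:=\frac{\eps^2}2\sum_k\hat V(k)\big(\rho^\B_k\rho^\B_{-k}-\|\phi_k\|^2\big)\;.
\end{equation}
Replacing $e_k$ by $u_t^*e_ku_t$ in these definitions gives $\phi_k(t)$, $\Wc(t)$, and $\Wc_\B(t)$. We denote by $\Ub(t)$ the quasifree evolution with $i\partial_t\Ub(t)=\Wc_\B(t)\Ub(t)$ and $\Ub(0)=1$.

We measure bosonic states by their expansions in coherent states,
\[
\tn{\Phi}:=\inf\Big\{\int(1+\|f\|)^6\,\di|\mu|(f)\ :\ \Phi=\int W(f)\Omega\,\di\mu(f)\Big\}\;,
\]
where $\mu$ runs over complex Borel measures on $\Pf$. Thus $\tn\Omega=1$. By Lemma~\ref{lem:mbos}, a state $\xi$ of $m\ge1$ bosons in $d$ modes satisfies
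\begin{equation}\label{eq:tnm}
\tn\xi\le Cm^{13/4}\tbinom{m+d-1}{m}^{1/2}\|\xi\|\;.
\end{equation}

\subsection{Bogoliubov Transformation}

Consider the homogeneous gas with $\hat V\ge0$, and let $L_k:=(\BF+k)\setminus\BF$. Identifying $p\in L_k$ with $|p\rangle\langle p-k|$, we have $\Pf=\bigoplus_{k\ne0}\ell^2(L_k)$, and $\phi_k$ is the constant function $1$ on $L_k$. Let $\lambda=\bigoplus_k\lambda_k$ be multiplication by $\lambda_k(p):=\hbar(|p|^2-|p-k|^2)\ge\hbar$. The kinetic energy is bosonized exactly:
\begin{equation}\label{eq:inter}
\hbar^{-1}(H_N-E_N^{\rm pw})J=J\,\dG(\lambda)+\Wc J\;.
\end{equation}
The effective Hamiltonian is therefore $\HB:=\dG(\lambda)+\Wc_\B$. With $B_k:=\eps^2\hat V(k)|\phi_k\rangle\langle\phi_k|$, define real symmetric matrices on $\ell^2(L_k)$ by
\begin{gather*}
e^{-2K_k}:=\lambda_k^{-1/2}\big(\lambda_k^{1/2}(\lambda_k+2B_k)\lambda_k^{1/2}\big)^{1/2}\lambda_k^{-1/2}\;,\\
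G_k:=\tanh K_k\;,\qquad \Kf_k:=e^{-K_k}\lambda_ke^{-K_k}\;.
\end{gather*}
Let $G\in\Pf\otimes\Pf$ be the symmetric tensor
\[
G:=\sum_k\sum_{p,p'\in L_k}G_k(p,p')\,|p\rangle\langle p-k|\otimes|-p'\rangle\langle k-p'|\;,
\]
define $K$ in the same way, and let $\Kf:=\bigoplus_k\Kf_k$. The usual diagonalization of quadratic bosonic Hamiltonians (see, e.\,g., \cite[Section~3]{CHN23a}) gives
\begin{equation}\label{eq:diag}
T^*\HB T=\hbar^{-1}E_N^{\rm RPA}+\dG(\Kf)\;,\qquad T:=\exp\big(\tfrac12c^*(K)-\hc\big)\;.
\end{equation}
The RPA energy, and an exchange correction that we need for singular potentials, are
\begin{align*}
E_N^{\rm RPA}&=\frac1{2N}\sum_k\sum_{p,p'\in L_k}\hat V(k)\,G_k(p,p')\;,\\
E_N^{\rm ex}&:=-\frac1{2N}\sum_k\sum_{p,p'\in L_k}\hat V(p+p'-k)\,G_k(p,p')\;.
\end{align*}
We set $E_N:=E_N^{\rm pw}+E_N^{\rm RPA}+E_N^{\rm ex}$.

\subsection{Main Results: Norm Approximation}

For the homogeneous gas let
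\[
\sigma_N^2:=\sum_k\hat V(k)^2\min\{|k|,\kF\}\;,\qquad \Pf_0:=\bigoplus_{0<|k|\le2\kF}\ell^2(L_k)\;.
\]
Note that $\sigma_N$ is bounded if $V\in H^{1/2}$, that $\sigma_N\simeq|\log\hbar|^{1/2}$ for the Coulomb potential $\hat V(k)=g|k|^{-2}$ with $g>0$, and that $\sigma_N=o(\hbar^{-1/2})$ for every $V\in L^2$.

\begin{thm}[Homogeneous gas]\label{thm:hom}
Let $\hat V\in\ell^2$ be non--negative and even. There is a constant $C$, depending only on $V$, such that the following holds for all large $\kF$ and all $t\in\mathbb{R}$.

\emph{(a)} Let $m\ge0$ and $f_1,\dots,f_m\in\Pf_0$. Set $\xi_t:=c^*(e^{-it\Kf}f_1)\cdots c^*(e^{-it\Kf}f_m)\Omega$ and $\xi:=\xi_0$. Then
\begin{equation}\label{eq:main1}
\big\|e^{-iH_Nt/\hbar}JT\xi-e^{-iE_Nt/\hbar}JT\xi_t\big\|\le C^{m+1}\sigma_N\,\hbar\,|t|\,\|\xi\|\;.
\end{equation}
If $\|f\|_\op\le\delta\|f\|$ on the span of the $f_i$ and $C^{m+1}(\delta^2+\hbar)\le1$, then $\|JT\xi\|\ge C^{-m-1}\|\xi\|$.

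\emph{(b)} If $\sum_k|k|^{1/2}\hat V(k)<\infty$, then for every $\Phi\in\mathcal F_\B$
\begin{equation}\label{eq:main2}
\big\|e^{-iH_Nt/\hbar}J\Phi-e^{-iE_N^{\rm pw}t/\hbar}Je^{-it\HB}\Phi\big\|\le C\,\hbar\,|t|\,\tn\Phi\;.
\end{equation}
\end{thm}

The second theorem needs neither translation invariance nor a sign of $\hat V$.

\begin{thm}[General initial data]\label{thm:gen}
Assume that $\sum_k|k|^2|\hat V(k)|<\infty$, that $N\hbar\ge1$, and that
\begin{equation}\label{eq:sc}
\big\|[e^{ix_j},\omega]\big\|^2+\big\|[\hbar\partial_{x_j},\omega]\big\|^2\le C_0N\hbar\;,\qquad j=1,2,3\;.
\end{equation}
Let $\gamma_t:=\frac{\eps^2}2\int_0^t\sum_k\hat V(k)\big(|\tr\omega_se_k|^2+\|\omega_se_k\omega_s\|^2\big)\di s$. There is a constant $C$, depending only on $V$ and $C_0$, such that for all $\Phi\in\mathcal F_\B$ and $t\in\mathbb{R}$
\begin{equation}\label{eq:main3}
\big\|e^{-iH_Nt/\hbar}J\Phi-e^{i\gamma_t}\Gamma(u_t)J\,\Ub(t)\Phi\big\|\le\frac{C|t|\exp(Ce^{C|t|})}{\sqrt{N\hbar}}\,\tn\Phi\;.
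\end{equation}
\end{thm}

Quadratic Hamiltonians preserve the parity of the number of bosons. This limits their accuracy.

\begin{thm}[Optimality]\label{thm:opt}
Consider the homogeneous gas. Let $\hat V\ge0$ be either nonzero with finite support, or the Coulomb potential. There is $c>0$ such that for all large $\kF$ there is a normalized one--boson state $\xi$ over $\Pf_0$ with
\[
\liminf_{t\to0}\,|t|^{-1}\big\|P_2e^{-iH_Nt/\hbar}JT\xi\big\|\ge c\,\sigma_N\hbar\;.
\]
If $\hat V$ has finite support, then also $\|P_2e^{-iH_Nt/\hbar}JT\xi\|\ge c\,\hbar|t|$ for all $|t|\le c$.
\end{thm}

For this $\xi$, and for $\Phi=T\xi$, all the approximating states above contain an odd number of pairs and are annihilated by $P_2$. So the rate $\hbar$ in \eqref{eq:main1}, \eqref{eq:main2}, and \eqref{eq:main3} cannot be improved, and the Coulomb logarithm cannot be removed from \eqref{eq:main1}.

\begin{rems}\
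\begin{enumerate}
\item The states $JT\xi$ are patch--free analogues of those in \cite{BNPSS22}. The initial data of \cite{BNPSS22} themselves are covered by Theorem~\ref{thm:hom}(b), with total error $C_m(\hbar|t|+N^{-4/9})$; see the end of Section~\ref{sec:coh}. The approximation holds for $|t|\ll N^{1/3}$ instead of $|t|\ll N^{1/45}$.

\item Estimate \eqref{eq:main1} allows $m\le c\log N$, compared with $m\ll\log N/\log\log N$ in \cite{BNPSS22}. By \eqref{eq:tnm}, estimates \eqref{eq:main2} and \eqref{eq:main3} allow $m$ to be a small power of $N$ if the number of modes is fixed.

\item Suppose that $\Kf f_i=\mu_if_i$. Dividing \eqref{eq:main1} by $|t|$ and letting $t\to0$ gives approximate eigenstates,
\[
\Big\|\Big(H_N-E_N-\hbar\sum_i\mu_i\Big)JT\xi\Big\|\le C^{m+1}\sigma_N\hbar^2\|\xi\|\;.
\]
For the Coulomb potential, norm estimates of this type were proved in \cite{CHN22} for an effective Hamiltonian, in a different scaling. The quantity $\sigma_N$ also governs the error in the energy upper bound of \cite{CHN23b}.

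\item Theorem~\ref{thm:gen} is a fermionic counterpart of the norm approximation for bosons in \cite{LNS15}. Taking $\Phi=\Omega$, it describes the evolution of the Slater determinant $\Psi_\omega$. Condition \eqref{eq:sc} is a Hilbert--Schmidt version of the semiclassical structure of \cite{BPS14}. It holds, for example, for the Fermi ball conjugated by $e^{i\vartheta(x)/\hbar}$ with $\vartheta$ smooth, which describes a gas with a macroscopic velocity field.

\item We do not treat the Coulomb potential for general initial data, where even the derivation of the Hartree--Fock equation for pure states is, as far as we know, only conditional \cite{PRSS17}. We do not decide whether the Coulomb logarithm is needed at a fixed time $t\ne0$. We claim no optimality in $m$ or for large $t$.
\end{enumerate}
\end{rems}

Several ingredients come from earlier work. The map $J$ goes back to Usui \cite{Usu60}, and the Slater determinants $e^{b^*(f)}\Psi_\omega$ to Thouless \cite{Tho60}. Random superpositions of Slater determinants are used in stochastic mean--field methods \cite{JC02}. The state $JT\Omega$ is the ring coupled--cluster state, whose relation to the RPA and to $E_N^{\rm ex}$ is known in physics \cite{Fre77,SHS08}. The norm $\tn\cdot$ is modelled on Feichtinger's algebra \cite{Fei81}. Pair operators without patches and the kernel $K_k$ are taken from \cite{CHN23a}, and our treatment of exchange terms is guided by \cite{CHN23b}. As in \cite{BNPSS22}, the linear growth in time comes from Duhamel's formula around a stationary state.

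\paragraph{Organization of the paper.} Section~\ref{sec:key} computes the error $\Wc J-J\Wc_\B$ on coherent states. Section~\ref{sec:coh} studies the norm $\tn\cdot$. These two sections contain the main work for regular potentials. Sections~\ref{sec:kernel} and~\ref{sec:err} treat singular potentials. Theorems~\ref{thm:hom} and~\ref{thm:gen} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:opt} in Section~\ref{sec:opt}.

\section{Bosonization Map: Key Estimates}\label{sec:key}

The first lemma is a form of the bound of Yang and Bell on fermionic reduced density matrices \cite{Yan62,Bel62}. We include the short proof.

\begin{lem}[Pair operator bounds]\label{lem:yang}
For $A\in\Pf^{\otimes n}$ we have
\[
\|b^*(A)\psi\|+\|b^*(A)^*\psi\|\le C_n\|A\|\,\|(\Nc+1)^{n/2}\psi\|\;.
\]
\end{lem}
\begin{proof}
Let $\mathsf A=\sum A(x_1,\dots,x_s)a_{x_1}\cdots a_{x_s}$, with fermionic annihilation operators $a_x$ and an antisymmetric kernel. We claim that, on vectors with at most $M\ge1$ particles,
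\[
\|\mathsf A\psi\|\le C_s\|A\|\,M^{\lfloor s/2\rfloor/2}\|\psi\|\;.
\]
This is trivial for $s=0$, and we use induction. Let $\mathsf A_x$ be the operator with kernel $A(\cdot,x)$. For even $s$, we write $\mathsf A=\sum_x\mathsf A_xa_x$ and obtain
\[
\|\mathsf A\psi\|\le CM^{(s-2)/4}\sum_x\|A(\cdot,x)\|\,\|a_x\psi\|\le CM^{s/4}\|A\|\,\|\psi\|\;.
\]
For odd $s$, we use $\mathsf A^*\mathsf A\le\mathsf A^*\mathsf A+\mathsf A\mathsf A^*$ and normal order $\mathsf A\mathsf A^*$. The term without contractions is $-\mathsf A^*\mathsf A$. The others are multiples of $\sum_x\mathsf A_x^*\mathsf A_x$, where $x$ runs over $j$--tuples with $1\le j\le s$. The induction hypothesis applies to these terms, and the claim follows.

After a particle--hole transformation, $b^*(A)^*$ has the form $\mathsf A$ with $s=2n$, and $\Nc$ is half the particle number. The bound for $b^*(A)$ follows by taking adjoints on each sector.
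\end{proof}

We write $\Ec(f):=e^{c^*(f)}\Omega=e^{\|f\|^2/2}W(f)\Omega$. Since $f^2=0$,
\[
J\Ec(f)=e^{b^*(f)}\Psi_\omega=\Gamma(1+f)\Psi_\omega\;.
\]

\begin{lem}[Coherent states]\label{lem:coh}
For $f,g\in\Pf$ and every function $F$,
\begin{gather}
\|F(\Nc)J\Ec(f)\|\le\|F(\Nc_\B)\Ec(f)\|\;,\label{eq:dom}\\
\big|\langle JW(f)\Omega,JW(g)\Omega\rangle-\langle W(f)\Omega,W(g)\Omega\rangle\big|\le\tfrac12\|f^*g\|^2\;.\label{eq:overlap}
\end{gather}
\end{lem}
\begin{proof}
We have $\langle J\Ec(f),J\Ec(g)\rangle=\det(1+f^*g)$ and $\langle\Ec(f),\Ec(g)\rangle=e^{\tr f^*g}$. Hence $\|P_nJ\Ec(f)\|^2$ is the $n$-th elementary symmetric function of the eigenvalues of $f^*f$. It is at most $\|f\|^{2n}/n!$, which gives \eqref{eq:dom}. If $a_j$ are the eigenvalues of $f^*g$, telescoping gives
\[
\Big|\prod_j(1+a_j)-\prod_je^{a_j}\Big|\le\frac12\Big(\sum_j|a_j|^2\Big)e^{\sum_j|a_j|}\;.
\]
By Weyl's inequalities, $\sum|a_j|^2\le\|f^*g\|^2$ and $\sum|a_j|\le\|f\|\|g\|\le\frac12(\|f\|^2+\|g\|^2)$. This proves \eqref{eq:overlap}.
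\end{proof}

\begin{lem}[Action on Slater determinants]\label{lem:slater}
Let $Z_1,Z_2$ be bounded operators and $f\in\Pf$. Set $\eta_i:=\omega Z_i(\omega+f)$ and $\alpha_i:=(q-f)Z_i(\omega+f)\in\Pf$. On the vector $J\Ec(f)$, the operator $\dG(Z_i)$ acts as $\tr\eta_i+b^*(\alpha_i)$, and $\dG(Z_1)\dG(Z_2)-\dG(Z_1Z_2)$ acts as
\[
\big(\tr\eta_1+b^*(\alpha_1)\big)\big(\tr\eta_2+b^*(\alpha_2)\big)-\tr\eta_1\eta_2-b^*(\alpha_1\eta_2+\alpha_2\eta_1)\;.
\]
\end{lem}
\begin{proof}
Conjugation by $\Gamma(1+f)$ replaces $Z_i$ by $(1-f)Z_i(1+f)$ and leaves all $b^*$--operators unchanged. So it suffices to consider $f=0$. The identity
\[
\dG(Z)\Psi_\omega=\big(\tr\omega Z\omega+b^*(qZ\omega)\big)\Psi_\omega
\]
is the first claim. It also shows that $\dG(Z)\Psi_\omega$ depends only on $Z\omega$. Commuting $\dG(Z_1)$ with $b^*(\alpha_2)$,
\[
\dG(Z_1)\dG(Z_2)\Psi_\omega=\big(\tr\eta_2+b^*(\alpha_2)\big)\dG(Z_1)\Psi_\omega+\dG([Z_1,\alpha_2])\Psi_\omega\;.
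\]
The second claim follows from $([Z_1,\alpha_2]-Z_1Z_2)\omega=-\eta_1\eta_2-\alpha_1\eta_2-\alpha_2\eta_1$.
\end{proof}

For $\hat V\in\ell^1$ we define the error term
\[
\Rc:=\Wc J-J\Wc_\B\;.
\]
It extends to a bounded operator, because $J$ vanishes on the sectors with more than $N$ bosons.

\begin{lem}[Error term on coherent states]\label{lem:R}
Let $\zeta_k(f):=qe_kf-fe_k\omega-fe_kf$. Then $\Rc\,\Ec(f)=\eps^2\sum_k\hat V(k)\,r_k(f)\,J\Ec(f)$, where
\begin{equation}\label{eq:r}
\begin{split}
r_k(f):={}&\big(\langle\phi_k,f\rangle+b^*(\phi_{-k})\big)b^*(\zeta_k(f))+\tfrac12b^*(\zeta_k(f))\,b^*(\zeta_{-k}(f))\\
&-b^*\big((q-f)e_k(\omega+f)e_{-k}(\omega+f)\big)-\tr(e_k\omega e_{-k}f)-\tfrac12\tr(e_kfe_{-k}f)\;.
\end{split}
\end{equation}
Moreover, with a universal constant $C$,
\begin{equation}\label{eq:Rbound}
\|\Rc\Phi\|\le C\eps^2\sum_k|\hat V(k)|\,(1+\|\phi_k\|)\,\tn\Phi\;.
\end{equation}
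Both statements remain true if $e_k$ is replaced by $u_t^*e_ku_t$.
\end{lem}
\begin{proof}
We only use that the $e_k$ are unitary with $e_k^*=e_{-k}$. Apply Lemma~\ref{lem:slater} with $Z_1=e_k$ and $Z_2=e_{-k}$, and label its quantities by $\pm k$. Then $\dG(Z_1Z_2)=N$ and
\[
\alpha_k=\phi_k+\zeta_k(f)\;,\qquad\tr\eta_k=\tr\omega e_k+\langle\phi_{-k},f\rangle\;,\qquad N-\|\phi_{\pm k}\|^2=\tr(e_k\omega e_{-k}\omega)\;.
\]
Thus $\rho_k\rho_{-k}-\|\phi_k\|^2$ acts on $J\Ec(f)$ as
\begin{multline*}
\big(\langle\phi_{-k},f\rangle+b^*(\alpha_k)\big)\big(\langle\phi_k,f\rangle+b^*(\alpha_{-k})\big)-b^*(\alpha_k\eta_{-k}+\alpha_{-k}\eta_k)\\
-\tr\big(e_k(\omega+f)e_{-k}(\omega+f)\big)+\tr(e_k\omega e_{-k}\omega)\;.
\end{multline*}
On the other hand, $\rho^\B_k\rho^\B_{-k}-\|\phi_k\|^2$ acts on $\Ec(f)$ as
\[
\big(\langle\phi_{-k},f\rangle+c^*(\phi_k)\big)\big(\langle\phi_k,f\rangle+c^*(\phi_{-k})\big)\;.
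\]
Subtracting and using $\hat V(k)=\hat V(-k)$ gives \eqref{eq:r}.

Next, we have
\begin{gather*}
\|\zeta_k(f)\|\le(1+\|f\|)^2\;,\qquad\|\alpha_k\eta_{-k}\|\le(\|\phi_k\|+\|\zeta_k(f)\|)(1+\|f\|)\;,\\
|\tr(e_k\omega e_{-k}f)|\le\|\phi_k\|\|f\|\;,\qquad|\tr(e_kfe_{-k}f)|\le\|f\|^2\;.
\end{gather*}
By Lemma~\ref{lem:yang} and \eqref{eq:dom}, each of the at most two factors $b^*(g)$ applied to $JW(f)\Omega$ costs $C\|g\|(1+\|f\|)$. Hence
\[
\|r_k(f)JW(f)\Omega\|\le C(1+\|\phi_k\|)(1+\|f\|)^6\;.
\]
Integration with respect to $\mu$ yields \eqref{eq:Rbound}.
\end{proof}

\section{Superpositions of Coherent States}\label{sec:coh}

\begin{lem}[States with $m$ bosons]\label{lem:mbos}
Let $\xi$ be a state of $m\ge1$ bosons over a subspace $\mathfrak M\subset\Pf$ of dimension $d$, and let $d_m:=\binom{m+d-1}m$. Then $\xi=\int W(f)\Omega\,\di\mu(f)$ for a measure on $\{f\in\mathfrak M:\|f\|^2=m\}$ of total variation at most $2m^{1/4}d_m^{1/2}\|\xi\|$. If $\|f\|_\op\le\delta\|f\|$ on $\mathfrak M$, then
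\begin{equation}\label{eq:iso}
\big|\|J\xi\|^2-\|\xi\|^2\big|\le2\delta^2m^{5/2}d_m\|\xi\|^2\;.
\end{equation}
\end{lem}
\begin{proof}
Let $\di u$ be the uniform probability measure on the unit sphere of $\mathfrak M$. By Schur's lemma, $d_m\int|u^{\otimes m}\rangle\langle u^{\otimes m}|\,\di u$ is the identity on the $m$--boson sector over $\mathfrak M$. Averaging over the phase of $u$ removes all other sectors, so that
\[
\xi=\big(m!\,e^mm^{-m}\big)^{1/2}\,d_m\int\langle u^{\otimes m},\xi\rangle\,W(\sqrt m\,u)\Omega\,\di u\;.
\]
The first claim follows from $m!\,e^mm^{-m}\le e\sqrt m$ and $\int|\langle u^{\otimes m},\xi\rangle|^2\di u=\|\xi\|^2/d_m$. The second follows from \eqref{eq:overlap}, since $\|f^*g\|\le\delta m$ on the support of $\mu$.
\end{proof}

\begin{lem}[Stability under Bogoliubov transformations]\label{lem:stab}
Let $\Theta$ be a real linear symplectic map of $\Pf$ such that $\Theta\Theta^\intercal-1$ is trace class. Let $\Lambda$ be the product of those singular values of $\Theta$ that exceed $1$. If $\Ub$ is unitary and $\Ub W(f)=W(\Theta f)\Ub$ for all $f$, then
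\[
\tn{\Ub\Phi}\le C\Lambda^7\tn\Phi\;.
\]
\end{lem}
\begin{proof}
By the polar decomposition, $\Theta$ is a complex unitary followed by a map of the form $f_j\mapsto e^{r_j}f_j$, $if_j\mapsto e^{-r_j}if_j$, with $(f_j)$ orthonormal and $r_j\ge0$. Thus $\Lambda=\exp\sum_jr_j$. Up to a phase, $\Ub\Omega$ is the product over $j$ of the squeezed vacua
\[
(\cosh r_j)^{-1/2}\exp\big(\tfrac12\tanh r_j\,c^*(f_j)^2\big)\Omega\;.
\]
Let $x_j$ be independent standard real Gaussian variables, and let $s_j^2:=\frac12(e^{2r_j}-1)$. A Gaussian integration gives
\[
\Eb\,W(s_jx_jf_j)\Omega=(1+s_j^2)^{-1/2}\exp\Big(\frac{s_j^2}{2(1+s_j^2)}c^*(f_j)^2\Big)\Omega\;.
\]
Here $s_j^2/(1+s_j^2)=\tanh r_j$ and $1+s_j^2=e^{r_j}\cosh r_j$. Therefore, up to a phase,
\[
\Ub W(f)\Omega=\Lambda^{1/2}\,\Eb\,W(\Theta f)W(Y)\Omega\;,\qquad Y:=\sum_js_jx_jf_j\;.
\]
The vector $W(\Theta f)W(Y)\Omega$ is a phase times $W(\Theta f+Y)\Omega$. Moreover, $\|\Theta f\|\le\Lambda\|f\|$ and $\Eb\|Y\|^6\le15(\sum_js_j^2)^3\le15\Lambda^6$. The claim follows.
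\end{proof}

The next lemma is needed only for the comparison with \cite{BNPSS22}.

\begin{lem}[Quasi--bosonic transformations]\label{lem:compare}
Let $\mathfrak D\subset\Pf$ be a finite--dimensional subspace on which $\|f\|_\op\le\delta\|f\|$, with $\delta\le1$. Let $K'=\sum_jr_jf_j\otimes f_j$, with $f_j\in\mathfrak D$ orthonormal, $r_j\ge0$, and $\sum_jr_j\le L$. For every $m$--boson state $\xi$ over $\mathfrak D$ of product form,
\[
\big\|e^{\frac12b^*(K')-\hc}J\xi-Je^{\frac12c^*(K')-\hc}\xi\big\|\le C_{L,m}\,\delta^2\|\xi\|\;.
\]
\end{lem}
\begin{proof}
Write $b(g):=b^*(g)^*=\dG(g^*)$. By Duhamel's formula it suffices to bound $b(f_j)^2J-Jc(f_j)^2$ on $e^{s(\frac12c^*(K')-\hc)}\xi$ for $0\le s\le1$. By Lemmas~\ref{lem:mbos} and~\ref{lem:stab}, applied over $\mathfrak D$, these states are superpositions of $W(f)\Omega$, $f\in\mathfrak D$, with $\int(1+\|f\|)^6\di|\mu|\le C_{L,m}\|\xi\|$. Apply Lemma~\ref{lem:slater} with $Z_1=Z_2=f_j^*$. Then $\eta=f_j^*f$, $\alpha=-ff_j^*f$, and
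\[
\big(b(f_j)^2J-Jc(f_j)^2\big)W(f)\Omega=\big(2\langle f_j,f\rangle b^*(\alpha)+b^*(\alpha)^2-\tr\eta^2-2b^*(\alpha\eta)\big)JW(f)\Omega\;.
\]
Since $\|\eta\|\le\delta\|f\|$ and $\|\alpha\|\le\delta^2\|f\|^2$, this has norm at most $C\delta^2(1+\|f\|)^6$.
\end{proof}

\paragraph{Initial data built from patches.} The initial state in \cite[Theorem~1.1]{BNPSS22} has the form $e^{\frac12b^*(K')-\hc}J\xi$, with $\|\xi\|\le C_m$. The space $\mathfrak D$ is spanned by indicator functions of disjoint patches in $L_k$, for finitely many $k$. With the parameters chosen there, each patch has at least $cN^{4/9}$ points, so $\delta^2\le CN^{-4/9}$. By the proof of \cite[Lemma~2.5]{BNPSS22}, for each $k$ the kernel is orthogonally equivalent to a direct sum of two semidefinite matrices. These have size at most $M$ and entries $O(1/M)$, where $M$ is the number of patches. Hence $L\le C$. The initial state is therefore within $C_mN^{-4/9}$ of $J\Phi$, where $\Phi=e^{\frac12c^*(K')-\hc}\xi$ and $\tn\Phi\le C_m$. This proves the first remark in the introduction.

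\section{Bogoliubov Kernel of the Homogeneous Gas}\label{sec:kernel}

In this section and the next we consider the homogeneous gas with $0\le\hat V\in\ell^2$, so that $\eps\simeq\hbar\simeq\kF^{-1}$. Constants may depend on $V$, but they are uniform over all truncations $\hat V\mathbf 1_{|k|\le R}$. We set
\[
w:=1-\kF^{-2}\Delta\;,\qquad\beta_k:=(1+|k|^2/\kF^2)^{-1}\;,\qquad\nu:=\sum_k\hat V(k)\beta_k\;.
\]
We use one number--theoretic estimate, from \cite[Appendix~A]{CHN23a} (see also \cite{BPSS23} and \cite[Lemma~2.1]{BNPSS22}). There is a constant $C$ such that for all $k\ne0$ and all large $\kF$
\begin{equation}\label{eq:lune}
\sum_{p\in L_k}\frac1{|p|^2-|p-k|^2}\le C\kF\;.
\end{equation}

\begin{lem}[Lattice sums]\label{lem:sums}
We have $|L_k|\ge c\kF^2|k|$ for $|k|\le\kF$. For all $k\ne0$,
\begin{gather}
|L_k|\le C\kF^2\min\{|k|,\kF\}\;,\qquad\eps^2\sum_{p\in L_k}\lambda_k(p)^{-1}\le C\beta_k\;,\label{eq:s1}\\
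\|\omega e_kw^{-1}\|_\op+\|\omega e_k\omega\|_\op\le C\beta_k\;.\label{eq:s2}
\end{gather}
Finally, with $w_1$ acting on $x_1$,
\begin{equation}\label{eq:s3}
\nu+\|V(x_1-x_2)w_1^{-1}\|_\op\le C\sigma_N\kF\;.
\end{equation}
\end{lem}
\begin{proof}
Each line $p+\mathbb{Z}k$ that meets $\BF$ contains one point of $L_k$ and at most $2\kF/|k|+1$ points of $\BF$. This gives the lower bound. For the upper bound, $|L_k|$ is subadditive in $k$, is $O(\kF^2)$ for $|k|=1$, and is at most $N$. The second bound in \eqref{eq:s1} is \eqref{eq:lune} if $|k|\le3\kF$. Otherwise it follows from $\lambda_k\ge\hbar|k|^2/3$. If $|p+k|\le\kF$, then $\beta_k^{-1}\le3w(p)$, which gives \eqref{eq:s2}.

The bound on $\nu$ follows from the Cauchy--Schwarz inequality and $\sum_k\beta_k^2/\min\{|k|,\kF\}\le C\kF^2$. The modes of $V$ with $|k|\le\kF$ have supremum norm at most $2\nu$. The remaining part $V_>$ satisfies, for fixed $x_2$,
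\[
\|V_>(\cdot-x_2)w^{-1}\|^2=\sum_{|k|>\kF}\hat V(k)^2\sum_pw(p)^{-2}\le C\sigma_N^2\kF^2\;.\qedhere
\]
\end{proof}

\begin{lem}[Bogoliubov kernel]\label{lem:G}
There is $\theta<1$ such that $y_k:=(1+G_k)\phi_k$ takes values in $[1-\theta,1]$, and
\begin{equation}\label{eq:G}
G_k(p,p')=-\eps^2\hat V(k)\frac{y_k(p)y_k(p')}{\lambda_k(p)+\lambda_k(p')}\;,\qquad\|G_k\|_\op\le\theta\;,\qquad\tr|G_k|\le C\hat V(k)\beta_k\;.
\end{equation}
Moreover $\|wG\|\le C$, where $w$ acts on either of the two particle indices.
\end{lem}
\begin{proof}
We drop the index $k$ and put $v:=\eps^2\hat V(k)$. By Brouwer's theorem there is $y\in[0,1]^{L_k}$ solving the following discrete form of Chandrasekhar's $H$--equation:
\[
y(p)=\Big(1+v\sum_{p'}\frac{y(p')}{\lambda(p)+\lambda(p')}\Big)^{-1}\;.
\]
By \eqref{eq:s1}, $y\ge(1+C\|\hat V\|_\infty)^{-1}=:1-\theta$. Let $\tilde G$ be given by the first formula in \eqref{eq:G} with this $y$. Then $\tilde G\phi=y-\phi$. All entries of $\tilde G$ have the same sign, so the Schur test gives $\|\tilde G\|_\op\le\theta$. Furthermore,
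\[
\lambda\tilde G+\tilde G\lambda=-v|y\rangle\langle y|=-(1+\tilde G)B(1+\tilde G)\;.
\]
Equivalently, the positive matrix $Z=(1-\tilde G)(1+\tilde G)^{-1}$ satisfies $Z\lambda Z=\lambda+2B$. The only positive solution of this equation is $e^{-2K}$, so $\tilde G=G$. Since
\[
-G=v\int_0^\infty|e^{-s\lambda}y\rangle\langle e^{-s\lambda}y|\,\di s\ge0\;,
\]
the trace bound follows from \eqref{eq:s1}. Finally, $w\le3/\beta_k$ on $L_k$, so that $\|wG\|^2\le C\sum_k\hat V(k)^2$.
\end{proof}

In particular, the sums defining $E_N^{\rm RPA}$ and $E_N^{\rm ex}$ converge absolutely. Let $S:=\frac12c^*(G)$ and $\tau:=\bigoplus_k(1-G_k^2)^{1/2}$. We recall the normal ordered form of $T$ \cite{Ber66}:
\begin{equation}\label{eq:T}
T=D\,e^S\,\Gamma(\tau)\,e^{-S^*}\;,\qquad D:=\prod_k\det(1-G_k^2)^{1/4}\in[c,1]\;.
\end{equation}
It shows that
\begin{equation}\label{eq:TW}
TW(f)\Omega=\varkappa(f)\,e^{c^*(\tau f)}e^S\Omega\;,\qquad|\varkappa(f)|\le1\;.
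\end{equation}
Write $G=\sum_jg_jf_j\otimes f_j$ with $(f_j)$ orthonormal, where the $g_j$ are the eigenvalues of the matrices $|G_k|$. If $\hat V$ has finite support, this sum is finite. We then define, with independent standard real Gaussians $x_j$,
\begin{equation}\label{eq:X}
X:=\sum_j\sqrt{g_j}\,x_jf_j\;,\qquad\text{so that}\qquad\Eb\,X\otimes X=G\;,\quad e^{c^*(f)}e^S\Omega=\Eb\,\Ec(f+X)\;.
\end{equation}

\begin{lem}[Number of pairs]\label{lem:mom}
There are $z>1$ and $C$ such that for all $f\in\Pf$
\[
\|z^\Nc Je^{c^*(f)}e^S\Omega\|\le Ce^{C\|f\|^2}\;.
\]
\end{lem}
\begin{proof}
Fix $z>1$ with $z^7\theta<1$. Split $G=G^<+G^>$ according to $|k|\le R_0$ and $|k|>R_0$. By Lemma~\ref{lem:yang}, $\frac12b^*(G^>)$ has norm at most $a(n+1)$ on $\{\Nc=n\}$, with $a=C\|G^>\|$. Hence
\begin{equation}\label{eq:power}
\frac1{j!}\Big\|\big(\tfrac12b^*(G^>)\big)^jP_n\Big\|_\op\le(2a)^j\binom{n+j}j\;.
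\end{equation}
By \eqref{eq:G} we can choose $R_0$, independently of $N$, so large that $1-2az^2\ge z^{-1}$. Summing over $j$,
\[
\big\|z^\Nc e^{\frac12b^*(G^>)}P_n\big\|_\op\le z^n(1-2az^2)^{-n-1}\le z^{2n+1}\;.
\]
Summing over $n$, we get $\|z^\Nc e^{\frac12b^*(G^>)}\psi\|\le C\|z^{3\Nc}\psi\|$.

We apply this to $\psi=\Eb\,J\Ec(f+X^<)$, where $X^<$ is the Gaussian vector \eqref{eq:X} associated with $G^<$. By \eqref{eq:dom},
\[
\|z^{3\Nc}\psi\|\le\Eb\,e^{z^6\|f+X^<\|^2/2}\le e^{C\|f\|^2}\,\Eb\,e^{z^7\|X^<\|^2/2}=e^{C\|f\|^2}\prod_{|k|\le R_0}\det(1-z^7|G_k|)^{-1/2}\;.
\]
The product is bounded by \eqref{eq:G}.
\end{proof}

\begin{lem}[Normalization]\label{lem:norm}
The lower bound on $\|JT\xi\|$ in Theorem~\ref{thm:hom}(a) holds.
\end{lem}
\begin{proof}
Let $\xi':=\Gamma(\tau)\xi$, so that $\|\xi'\|\ge(1-\theta^2)^{m/2}\|\xi\|$. By \eqref{eq:T},
\[
DJ\xi'=P_me^{-\frac12b^*(G)}JT\xi\;.
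\]
The bound \eqref{eq:power} also holds for $G$, with $a=C\|G\|$. It gives $\|P_me^{-\frac12b^*(G)}\|_\op\le(1+2a)^m$. It remains to compare $\|J\xi'\|$ with $\|\xi'\|$.

An element of $\ell^2(L_k)$ is a weighted shift, so its operator norm is its supremum norm. By \eqref{eq:G}, \eqref{eq:s1}, and $\lambda_k\ge\hbar$, each row of $G_k$ has norm at most $C\hbar^{1/2}\hat V(k)$. On $\ell^2(L_k)$, the operator $1-\tau$ is $G_k$ times a contraction. Hence, with $f^{(k)}$ the component of $f$ in $\ell^2(L_k)$,
\[
\|(1-\tau)f\|_\op\le C\hbar^{1/2}\sum_k\hat V(k)\|f^{(k)}\|\le C\hbar^{1/2}\|f\|\;.
\]
Thus \eqref{eq:iso} applies to $\xi'$, with $C(\delta+\hbar^{1/2})$ in place of $\delta$ and with $d_m\le4^m$. Under the assumption of the theorem it gives $\|J\xi'\|\ge\frac12\|\xi'\|$.
\end{proof}

\section{Error Term on Squeezed States}\label{sec:err}

For singular potentials, the sum over $k$ in \eqref{eq:Rbound} is too large, and so is $\tn{T\Omega}$ as estimated by Lemma~\ref{lem:stab}. We therefore carry out the Gaussian average \eqref{eq:X} before taking norms. In this section $\hat V$ has finite support, but no constant depends on the size of the support. We split $\sum_k\hat V(k)r_k=r^{\rm I}+r^{\rm II}$, where
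\[
r^{\rm I}(f):=\sum_k\hat V(k)\Big[\big(\langle\phi_k,f\rangle+b^*(\phi_{-k})\big)b^*(\zeta_k(f))+\tfrac12b^*(qe_kf)\,b^*(qe_{-k}f)\Big]\;.
\]
Correspondingly $\Rc=\Rc^{\rm I}+\Rc^{\rm II}$. Each of these two operators is $J$ times a normal ordered polynomial, obtained by reading $b^*$ as $c^*$ and each factor $f$ as an annihilation operator.

\begin{lem}[Gaussian average]\label{lem:avg}
Let $F\in\Pf$ with $\|wF\|<\infty$. Then
\[
\Eb\,r^{\rm I}(F+X)=\sum_{n=0}^2b^*\big(A^{\rm I}_n(F)\big)\;,\qquad\Eb\,r^{\rm II}(F+X)=NE_N^{\rm ex}+\sum_{n=0}^2b^*\big(A^{\rm II}_n(F)\big)\;,
\]
where $A_n^{\rm I}$ and $A_n^{\rm II}$ are polynomials of degree at most $4$ with values in $\Pf^{\otimes n}$, and
\[
\|A^{\rm I}_n(F)\|\le C\sigma_N\kF(1+\|wF\|)^4\;,\qquad\|A^{\rm II}_n(F)\|\le C\nu(1+\|wF\|)^4\;.
\]
\end{lem}
\begin{proof}
Put $Y:=F+X$. By Wick's rule, the expectation of a monomial in $Y$ is a sum over all ways of joining some of its factors in pairs. Each pair is replaced by the tensor $G$, and each remaining factor by $F$.

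\paragraph{Exchange contraction.} We first estimate $\chi_k:=\Eb\,Xe_kX$. For $p,p'\notin\BF$ and $h,h'\in\BF$, the covariance $\Eb\,X(p,h)X(p',h')$ vanishes unless $p+p'=h+h'$. In that case it equals $G_{p-h}(p,-p')$, and by \eqref{eq:G} its modulus is at most
\[
\frac{\eps^2\hat V(p-h)}{\hbar(|p|^2+|p'|^2-|h|^2-|h'|^2)}\;.
\]
The denominator is symmetric in $h$ and $h'$. In $\chi_k(p,h')$ we sum over $h=p'+k$, which forces $h'=p-k$. Thus $\chi_k\in\ell^2(L_k)$ and
\[
|\chi_k(p)|\le\sum_{p'\in L_{-k}}\frac{\eps^2\hat V(p-p'-k)}{\lambda_k(p)+\lambda_{-k}(p')}\le\frac{\eps^2\|\hat V\|_2}{2\lambda_k(p)^{1/2}}\Big(\sum_{p'\in L_{-k}}\frac1{\lambda_{-k}(p')}\Big)^{1/2}\;.
\]
With \eqref{eq:s1} we conclude that
\begin{equation}\label{eq:chi}
\|\chi_k\|\le C\beta_k\;.
\end{equation}
In particular, $\Eb\,\zeta_k(Y)=\zeta_k(F)-\chi_k$ has norm at most $C(1+\|F\|)^2$.

\paragraph{Terms in $r^{\rm I}$.} The vectors $\phi_k$ are orthogonal, and $\sum_k\hat V(k)^2\|\phi_k\|^2\le C\sigma_N^2\kF^2$ by \eqref{eq:s1}. Therefore
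\[
\Big\|\sum_k\hat V(k)\,\phi_{-k}\otimes\Eb\,\zeta_k(Y)\Big\|\le C\sigma_N\kF(1+\|F\|)^2\;.
\]
Next, $\Eb[\langle\phi_k,X\rangle X]=G_{-k}\phi_{-k}$ has norm at most $C\hat V(k)\|\phi_k\|$. With $\zeta_k'$ denoting the derivative of $\zeta_k$,
\[
\Eb\big[\langle\phi_k,Y\rangle\zeta_k(Y)\big]=\langle\phi_k,F\rangle\,\Eb\,\zeta_k(Y)+\zeta_k'(F)\,G_{-k}\phi_{-k}\;.
\]
The sum of these terms with weights $\hat V(k)$ is bounded by
\[
C(1+\|F\|)^2\sum_k\hat V(k)\|\phi_k\|\big(\|F^{(k)}\|+\hat V(k)\big)\le C\sigma_N\kF(1+\|F\|)^3\;.
\]
Finally, $\sum_k\hat V(k)\,\Eb[qe_kY\otimes qe_{-k}Y]$ is $(q\otimes q)V(x_1-x_2)$ applied to the two particle indices of $F\otimes F+G$. By \eqref{eq:s3} and Lemma~\ref{lem:G}, its norm is at most $C\sigma_N\kF(1+\|wF\|)^2$.

\paragraph{Terms in $r^{\rm II}$.} The operator $e_k\omega e_{-k}$ commutes with $\omega$, so $\tr(e_k\omega e_{-k}Y)=0$. What remains of $r_k$ is given by the following tensors:
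\begin{align*}
&\text{(i)}\quad\tfrac12\big(\zeta_k(Y)\otimes\zeta_{-k}(Y)-qe_kY\otimes qe_{-k}Y\big)\;,&&\text{(ii)}\quad-(q-Y)e_kYe_{-k}(\omega+Y)\;,\\
&\text{(iii)}\quad-(q-Y)e_k\omega e_{-k}(\omega+Y)\;,&&\text{(iv)}\quad-\tfrac12\tr(e_kYe_{-k}Y)\;.
\end{align*}
We show that their expectations are bounded by $C\beta_k(1+\|wF\|)^4$, apart from a constant in (iv). Summation over $k$ then gives the claim.

Expand (i) and (ii) in monomials. Since $Y=Y\omega$, each monomial contains a string $\omega e_{\pm k}\omega$ or $\omega e_{\pm k}Y$. Apply Wick's rule, and replace each pair of neighbouring factors $Ye_{\pm k}Y$ that are joined to each other by $\chi_{\pm k}$. Every resulting term is built from at most four tensors $F$, $G$, $\chi_{\pm k}$ by two operations. One is to apply an operator of norm at most one to a single index. The other is to contract two indices that belong to \emph{different} tensors. By the Cauchy--Schwarz inequality, adding one tensor at a time, the norm of such a term is at most the product of the norms of its tensors. If $\chi_{\pm k}$ occurs, we gain a factor $\beta_k$ from \eqref{eq:chi}. Otherwise we gain it from \eqref{eq:s2}, at the price of a weight $w$ on one particle index of one tensor $F$ or $G$.

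Since $e_k\omega e_{-k}$ commutes with $\omega$, term (iii) equals $Ye_k\omega e_{-k}\omega-qe_k\omega e_{-k}Y$. This is linear in $Y$, and \eqref{eq:s2} applies.

The expectation of (iv) is $-\frac12\tr(e_kFe_{-k}F)-\frac12\Eb\tr(e_kXe_{-k}X)$. The first part is at most $C\beta_k\|wF\|^2$ by \eqref{eq:s2}. For the second part, the covariance of $X$ gives
\[
-\frac12\sum_k\hat V(k)\,\Eb\tr(e_kXe_{-k}X)=-\frac12\sum_l\sum_{p,p'\in L_l}\hat V(p+p'-l)\,G_l(p,p')=NE_N^{\rm ex}\;.\qedhere
\]
\end{proof}

\begin{lem}[Error term on squeezed states]\label{lem:sq}
For $f\in\Pf_0$ we have
\begin{align*}
\big\|\Rc^{\rm I}e^{c^*(f)}e^S\Omega\big\|&\le C\eps^2\sigma_N\kF\,e^{C\|f\|^2}\;,\\
\big\|(\Rc^{\rm II}-\hbar^{-1}E_N^{\rm ex}J)\,e^{c^*(f)}e^S\Omega\big\|&\le C\eps^2\nu\,e^{C\|f\|^2}\;.
\end{align*}
\end{lem}
\begin{proof}
We treat $\Rc^{\rm I}$; the argument for $\Rc^{\rm II}$ is the same, since $\eps^2N=\hbar^{-1}$. By \eqref{eq:X},
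\[
\Rc^{\rm I}e^{c^*(f)}e^S\Omega=\eps^2\,\Eb\big[r^{\rm I}(f+X)e^{b^*(X)}\big]e^{b^*(f)}\Psi_\omega\;.
\]
For polynomials $P$ we have $\Eb[P(x)e^{x\cdot s}]=e^{s\cdot s/2}\,\Eb P(x+s)$. This identity remains valid for the commuting nilpotent operators $s_j=\sqrt{g_j}\,b^*(f_j)$. Hence
\[
\Rc^{\rm I}e^{c^*(f)}e^S\Omega=\eps^2\sum_{n=0}^2b^*\big(A_n^{\rm I}(F)\big)\,Je^{c^*(f)}e^S\Omega\;,\qquad F=f+\sum_jg_jf_j\,b^*(f_j)\;,
\]
where the polynomials are to be expanded with the $b^*(f_j)$ as commuting coefficients.

By polarization and Lemma~\ref{lem:avg}, the homogeneous parts of $A_n^{\rm I}$ come from multilinear maps $M$ that are bounded by $C\sigma_N\kF$ with respect to the norm $\|w\,\cdot\|$. The expansion consists of boundedly many terms $b^*(A)$, where $0\le s\le4$ and
\[
A=\sum_{j_1,\dots,j_s}M(f,\dots,f,g_{j_1}f_{j_1},\dots,g_{j_s}f_{j_s})\otimes f_{j_1}\otimes\cdots\otimes f_{j_s}\;.
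\]
The summands are orthogonal. Moreover, $\sum_jg_j^2\|wf_j\|^2=\|wG\|^2\le C$, and $\|wf\|\le10\|f\|$ on $\Pf_0$. Thus $\|A\|\le C\sigma_N\kF(1+\|f\|)^4$. Each $A$ has at most six factors, so Lemmas~\ref{lem:yang} and~\ref{lem:mom} complete the proof.
\end{proof}

\section{Proof of Theorems \ref{thm:hom} and \ref{thm:gen}}\label{sec:proof}

We first adapt the propagation of commutator bounds from \cite{BPS14} to our setting.

\begin{lem}[Semiclassical structure]\label{lem:prop}
Under the assumptions of Theorem~\ref{thm:gen}, we have $\|\phi_k(t)\|\le C\eps^{-1}|k|e^{C|t|}$.
\end{lem}
\begin{proof}
Let $p_j=-i\partial_{x_j}$, $Q_j=[e^{ix_j},\omega_t]$, and $Q_j'=[\hbar p_j,\omega_t]$. From \eqref{eq:hartree} and the Jacobi identity,
\begin{align*}
i\hbar\partial_tQ_j&=(\mathsf h_t-\hbar^2p_j)Q_j-Q_j(\mathsf h_t+\hbar^2p_j)-\hbar\big(Q_j'e^{ix_j}+e^{ix_j}Q_j'\big)\;,\\
i\hbar\partial_tQ'_j&=[\mathsf h_t,Q_j']+\frac\hbar N\sum_kk_j\hat V(k)\tr(\omega_te_{-k})\,[e_k,\omega_t]\;.
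\end{align*}
The terms containing $\mathsf h_t$ generate multiplication from the left and right by unitaries, which preserves the Hilbert--Schmidt norm. Moreover, $\|[e_k,\omega_t]\|\le\sum_j|k_j|\|Q_j\|$ and $|\tr\omega_te_k|\le N$. Gr\"onwall's lemma and \eqref{eq:sc} give $\sum_j(\|Q_j\|+\|Q_j'\|)\le C\eps^{-1}e^{C|t|}$. The claim follows from $\|\phi_k(t)\|\le\|[e_k,\omega_t]\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Let $\Psi_t:=e^{-i\gamma_t}\Gamma(u_t)^*e^{-iH_Nt/\hbar}J\Phi$. From \eqref{eq:H}, \eqref{eq:hartree}, and \eqref{eq:W} we find $i\partial_t\Psi_t=\Wc(t)\Psi_t$, with a bounded self--adjoint generator. Duhamel's formula and \eqref{eq:Rbound} give
\begin{equation}\label{eq:duh}
\|\Psi_t-J\Ub(t)\Phi\|\le C\eps^2|t|\sup_{|s|\le|t|}\sum_k|\hat V(k)|\big(1+\|\phi_k(s)\|\big)\,\tn{\Ub(s)\Phi}\;.
\end{equation}
By Lemma~\ref{lem:prop}, the sum over $k$ contributes at most $C\eps^{-1}e^{C|t|}$.

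The evolution $\Ub(t)$ satisfies $\Ub(t)W(f)=W(\Theta_tf)\Ub(t)$, where $\Theta_t$ is the flow of the classical equation
\[
i\partial_tf=\eps^2\sum_k\hat V(k)\big(\langle\phi_k(t),f\rangle+\langle f,\phi_{-k}(t)\rangle\big)\phi_k(t)\;.
\]
Each summand is a real linear map of real rank at most two. The generator of $\Theta_t$ therefore has trace norm at most
\[
a(t):=4\eps^2\sum_k|\hat V(k)|\,\|\phi_k(t)\|^2\le Ce^{C|t|}\;.
\]
In particular $\Theta_t-1$ is trace class. The product of the $n$ largest singular values of $\Theta_t$ is the norm of its $n$-th exterior power. The generator of this exterior power has operator norm at most $a(t)$, for every $n$. Hence $\Lambda\le\exp|\int_0^ta(s)\di s|\le\exp(Ce^{C|t|})$. Inserting Lemma~\ref{lem:stab} in \eqref{eq:duh} proves \eqref{eq:main3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
We begin with (b). The bound \eqref{eq:duh} only requires $\hat V\in\ell^1$. For the homogeneous gas we have $\|\phi_k(s)\|^2=|L_k|\le C\kF^2|k|$ and $\Ub(t)=e^{it\dG(\lambda)}e^{-it\HB}$. Moreover,
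\[
e^{i\gamma_t}\Gamma(u_t)J=e^{-iE_N^{\rm pw}t/\hbar}Je^{-it\dG(\lambda)}\;.
\]
By \eqref{eq:diag}, $\Ub(t)$ equals $e^{it\dG(\lambda)}Te^{-it\dG(\Kf)}T^*$ up to a phase. Second quantized unitaries preserve $\tn\cdot$. For $T$ and $T^*$, Lemma~\ref{lem:stab} applies with
\[
\log\Lambda=\sum_k\tr|K_k|\le C\|\hat V\|_1\;,
\]
by \eqref{eq:G}. Thus $\tn{\Ub(t)\Phi}\le C\tn\Phi$ for all $t$, and \eqref{eq:duh} gives \eqref{eq:main2}.

For (a), assume first that $\hat V$ has finite support. By \eqref{eq:inter} and \eqref{eq:diag},
\[
\big(\hbar^{-1}(H_N-E_N)-i\partial_t\big)JT\xi_t=\big(\Rc-\hbar^{-1}E_N^{\rm ex}J\big)T\xi_t\;.
\]
By Lemma~\ref{lem:mbos} with $d\le m$, the state $\xi_t$ is a superposition of coherent states $W(f)\Omega$ with $f\in\Pf_0$ and $\|f\|^2=m$. The total variation of the measure is at most $C^{m+1}\|\xi\|$. (For $m=0$ this is trivial.) By \eqref{eq:TW}, Lemma~\ref{lem:sq}, and \eqref{eq:s3},
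\[
\big\|\big(\Rc-\hbar^{-1}E_N^{\rm ex}J\big)T\xi_t\big\|\le C^{m+1}\eps^2\sigma_N\kF\|\xi\|\;.
\]
Since $\eps^2\kF\le C\hbar$, Duhamel's formula gives \eqref{eq:main1}.

For general $\hat V\in\ell^2$, we apply this to $\hat V\mathbf 1_{|k|\le R}$ and let $R\to\infty$ at fixed $N$. The Hamiltonians converge strongly on their common domain $H^2$, so their unitary groups converge strongly. The matrices $K_k$ and $\Kf_k$ depend only on $\hat V(k)$. Hence $\xi_t$ does not depend on $R\ge2\kF$, and the transformations $T$ converge strongly. The energies converge by \eqref{eq:G} and dominated convergence. As $J$ is bounded, \eqref{eq:main1} passes to the limit. The lower bound on $\|JT\xi\|$ is Lemma~\ref{lem:norm}.
\end{proof}

\section{Proof of Theorem \ref{thm:opt}}\label{sec:opt}

\begin{proof}[Proof of Theorem \ref{thm:opt}]
Let $p:=(\lfloor3\kF/2\rfloor,0,0)$, $f:=|p\rangle\langle0|\in\Pf_0$, and $\xi:=c^*(\tau^{-1}f)\Omega$. Since $1\le\|\xi\|\le C$, we may omit the normalization. By \eqref{eq:T},
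\[
\psi:=JT\xi=D\,Jc^*(f)e^S\Omega\;.
\]
This vector contains only odd numbers of pairs. For $g\in\Pf$ let $d_kg:=qe_kg-ge_k\omega$ be the linear part of $\zeta_k(g)$.

\paragraph{Two--pair component of $H_N\psi$.} In this step we truncate $\hat V$ to a finite support. The truncation can be removed in \eqref{eq:matrix} below as in the previous proof, since the test vector $\Xi$ lies in $H^2$. By parity and \eqref{eq:inter},
\[
\hbar^{-1}P_2H_N\psi=D\,P_2\big(\Rc-\hbar^{-1}E_N^{\rm ex}J\big)c^*(f)e^S\Omega\;.
\]
Apply Lemma~\ref{lem:sq} to $sf$ with $s\in\mathbb{C}$ and $|s|=1$, and use Cauchy's formula. This shows that $\Rc^{\rm II}-\hbar^{-1}E_N^{\rm ex}J$ contributes $O(\eps^2\nu)$.

A monomial in $r^{\rm I}(g)$ with $n$ factors $b^*$ and of degree $j$ in $g$ changes the number of pairs by $n-j$. The part of $\Rc^{\rm I}$ that changes the parity is therefore
\[
\eps^2\sum_k\hat V(k)\,J\big(c^*(\phi_{-k})\,\dG(d_k)+\dG(d_k)\,c(\phi_k)\big)\;.
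\]
For the two--pair component, the first term acts on $c^*(f)\Omega$ and the second on $c^*(f)S\Omega$. We have
\[
c(\phi_k)c^*(f)S\Omega=\delta_{k,p}\,S\Omega+c^*(f)c^*(G_{-k}\phi_{-k})\Omega\;.
\]
The term with $\delta_{k,p}$ contributes $O(\eps^2\hat V(p))=O(\eps^2\nu)$. Also, $d_k$ vanishes on $\ell^2(L_{-k})$, because $\Pf$ contains no pair of total momentum zero. With $y_k=(1+G_k)\phi_k$ we obtain
\begin{equation}\label{eq:two}
\hbar^{-1}P_2H_N\psi=D\eps^2\sum_k\hat V(k)\,b^*(y_{-k})\,b^*(d_kf)\Psi_\omega+O(\eps^2\nu)\;.
\end{equation}

\paragraph{Test vector.} Let $\tilde\Xi$ be the part of the sum in \eqref{eq:two} with $|k|\le\kF/10$, and let $\Xi:=\tilde\Xi/\|\tilde\Xi\|$. For these $k$ we have $d_kf=|p+k\rangle\langle0|-|p\rangle\langle-k|$. The particles and holes in $y_{-k}$ lie within $\kF/10$ of the Fermi surface, and those in $d_kf$ are further away. All the Slater determinants in $\tilde\Xi$ are therefore distinct. By Lemmas~\ref{lem:sums} and~\ref{lem:G},
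\[
\|\tilde\Xi\|^2=2\sum_{|k|\le\kF/10}\hat V(k)^2\|y_k\|^2\ge c\,\kF^2\sum_{|k|\le\kF/10}\hat V(k)^2|k|\ge c\,\sigma_N^2\kF^2\;.
\]
The last step holds for both types of potential and large $\kF$. The rest of the sum in \eqref{eq:two} has norm at most $C(\sum_{|k|>\kF/10}\hat V(k)^2|L_k|)^{1/2}$, since the $y_k$ are orthogonal. This quantity and $\nu$ are $O(1)$ if $\hat V$ has finite support, and $O(\kF)$ for the Coulomb potential. In both cases they are $o(\sigma_N\kF)$. We conclude that
\begin{equation}\label{eq:matrix}
\hbar^{-1}|\langle H_N\Xi,\psi\rangle|\ge c\,\sigma_N\hbar\;.
\end{equation}
Since $\langle\Xi,\psi\rangle=0$ and $P_2\Xi=\Xi$, differentiating $\langle\Xi,e^{-iH_Nt/\hbar}\psi\rangle$ at $t=0$ proves the first claim.

\paragraph{Times of order one.} Let $\hat V$ have finite support. For large $\kF$ we have $\hat V(p)=0$, so $\xi_t=e^{-it\hbar|p|^2}\xi$. Put $\mathcal H:=\hbar^{-1}(H_N-E_N)-\hbar|p|^2$. Then \eqref{eq:main1} reads
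\[
\|e^{-it\mathcal H}\psi-\psi\|\le C\hbar|t|\;.
\]
We also have $\|\mathcal H\Xi\|\le C$, for three reasons. First, on each Slater determinant in $\Xi$, the operator $\dG(-\hbar\Delta)$ exceeds its value on $\Psi_\omega$ by $\hbar|p|^2+O(1)$. Second, $|E_N^{\rm RPA}|+|E_N^{\rm ex}|\le C\hbar$ by \eqref{eq:G} and \eqref{eq:s1}. Third,
\[
\rho_k=b^*(\phi_k)+b^*(\phi_{-k})^*+\dG(qe_kq+\omega e_k\omega)\;,
\]
and the last term has norm at most $2n$ on $\{\Nc=n\}$. By Lemma~\ref{lem:yang}, $\rho_k$ is thus $O(\kF)$ on states with at most three pairs, so that $\|\Wc\Xi\|\le C$.

Therefore
\[
\langle\Xi,e^{-it\mathcal H}\psi\rangle=-i\int_0^t\langle\mathcal H\Xi,e^{-is\mathcal H}\psi\rangle\,\di s=-it\,\hbar^{-1}\langle H_N\Xi,\psi\rangle+O(\hbar t^2)\;.
\]
Together with \eqref{eq:matrix}, this proves the second claim.
\end{proof}

\end{document}
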